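\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\oH}{\mathrm{H}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ks}{\mathrm{ks}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem*{nquestion}{Question}
\theoremstyle{remark}
\newtheorem*{nrem}{Remark}

\begin{document}

\title{A note on smoothings of aspherical $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there are closed aspherical $4$-manifolds with trivial Kirby--Siebenmann invariant that are not homotopy equivalent to any closed smooth $4$-manifold. We deduce that there are closed aspherical smooth $5$-manifolds that fibre over the circle topologically but not smoothly.
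\end{abstract}

\maketitle

A closed connected topological $4$-manifold $M$ is called \emph{stably smoothable} if $M\sharp^g(S^2\times S^2)$ has a smooth structure for some $g\ge0$. This happens exactly when the Kirby--Siebenmann invariant $\ks(M)\in\bfZ/2$ vanishes \cite[8.6]{FQ}. Donaldson's theorem \cite{Don83} provides simply connected manifolds that are stably smoothable but not smoothable. We are concerned with the opposite extreme:

\begin{nquestion}
Does every closed aspherical $4$-manifold with trivial Kirby--Siebenmann invariant admit a smooth structure?
\end{nquestion}

Closed aspherical manifolds without a smooth structure were constructed by Davis and Hausmann in high dimensions \cite{DH} and by Davis and Januszkiewicz in dimension $4$ \cite[Theorem 5a.1]{DJ}. The latter example is detected by $\ks$, and to our knowledge so are all $4$-dimensional examples in the literature. The Question arises in work of Davis, Fowler, and Lafont, whose construction of non-triangulable aspherical manifolds would extend to dimension $5$ if the answer were positive \cite[Remark (a)]{DFL}. The idea of obstructing smooth aspherical $4$-manifolds by gauge theory appears in work of Zentner \cite{Zen}. Two neighbouring problems have been addressed recently: smoothings of aspherical $4$-manifolds need not be unique \cite{DHHRS}, and the preprint \cite{OAI} constructs a $4$-dimensional Poincar\'e duality group that has no topological manifold model at all.

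Our first result answers the Question negatively.

\begin{bigthm}\label{thm:A}
There is a closed oriented aspherical topological $4$-manifold $M$ with $\ks(M)=0$ that is not homotopy equivalent to any closed smooth $4$-manifold.
\end{bigthm}

The examples are among those of Davis \cite{Dav83}. Let $\Sigma$ be the Poincar\'e homology sphere and choose a flag triangulation of it without empty squares \cite[Proposition 2.13]{PS}. The associated right-angled Coxeter group $W$ is word hyperbolic \cite[Corollary 12.6.3]{Dav08}. For a compact $4$-manifold $V$ with boundary $\Sigma$, let $U(V)$ be the manifold glued from copies of $V$ indexed by $W$ by reflecting in the dual $3$-cells of the triangulation. By Freedman's work, $\Sigma$ bounds a contractible topological manifold $\Delta$ \cite[9.3C]{FQ}. We prove Theorem~\ref{thm:A} for
\[M_\Gamma=U(\Delta)/\Gamma,\]
where $\Gamma\le W$ is \emph{any} torsion-free subgroup of finite index consisting of elements of even length. This manifold is closed, oriented, and aspherical. It is the union of a smooth manifold and $[W:\Gamma]$ copies of $\Delta$, and this number is even, so $\ks(M_\Gamma)=0$. The class of these manifolds is closed under finite covers. They all have signature zero, since the reflections act on a finite cover, so the theorems of Donaldson and Furuta \cite{Don83,Fur} say nothing about them.

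Our second result concerns $M_\Gamma\times S^1$, which is smoothable because its Kirby--Siebenmann class vanishes \cite{KS}.

\begin{bigthm}\label{thm:B}
There is a closed aspherical smooth $5$-manifold that is a topological fibre bundle over $S^1$, but none of whose finite covers is a smooth fibre bundle over $S^1$.
\end{bigthm}

\begin{nrem}
The proof of Theorem~\ref{thm:A} runs the orbifold argument of Fintushel and Stern \cite{FS} on the double of a large piece of the stabilised universal cover. As in Taubes' work on periodic ends \cite{Tau87}, periodicity supplies uniform constants. The double has large $b^+$, which we compensate by three extra variables for each positive class, in the spirit of the obstruction spaces in \cite{Tau84,Don86}. These variables only make sense where the curvature is small. The main point is to keep it small near the seam of the double, and we do so by stretching the metric along walls that are chosen depending on the connection.
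\end{nrem}

\subsection*{Proof of Theorem~\ref{thm:A}}
Suppose that a closed smooth $4$-manifold $N$ is homotopy equivalent to $M_\Gamma$. We may replace $\Gamma$ by a subgroup of finite index whenever convenient.

The copies of $V$ in $U(V)$ are the \emph{chambers}, and the fixed sets of reflections are the \emph{walls}. The \emph{carrier} of a wall $H$ is the set of $w\in W$ whose chamber meets $H$. We write $d$ for the word metric and $d(w,H)$ for the distance to the carrier. We use the following standard facts \cite[Chapters 4, 8, and 10]{Dav08}. Carriers are convex, a geodesic crosses each wall at most once, and finite sets have finite convex hulls. The union of the chambers indexed by a ball, or by a finite convex set $T$, is a boundary connected sum of these chambers. Applied inside a wall, this shows that a wall with chambers of $T$ on both sides meets their union in a $3$-ball.

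Let $A$ be a connection with curvature $F$ on an oriented Euclidean bundle $E$ of rank $3$. We identify $E$ with its adjoint bundle, so that $d_A^2s=F\times s$. Unmarked norms are $L^2$-norms. For a subset $Y$ of an oriented Riemannian $4$-orbifold we call $\|F\|_Y^2$ the \emph{energy} on $Y$ and set
\[q(Y)=-\int_Y\langle F\wedge F\rangle=\|F^-\|_Y^2-\|F^+\|_Y^2 .\]
For closed $Y$ this equals $-4\pi^2p_1(E)$. We put $\kappa=4\pi^2/30$, so the basic instanton on $\bfR^4$ has energy $120\kappa$. A \emph{domain} is a compact connected smooth submanifold of codimension $0$.

\medskip
\noindent We begin with three preliminary facts. Only the first involves $N$.

\begin{enumerate}[label=(\alph*),wide,itemsep=6pt,series=facts]
\item\label{a} \emph{After shrinking $\Gamma$, there is a smooth manifold $X$ with a free cocompact $\Gamma$-action, glued from smooth simply connected chambers $X_w$ in the same pattern as $U(\Delta)$, with the following property. There is a locally finite $\Gamma$-invariant family of disjoint simply connected domains in $X$ bounded by $3$-spheres, called the summands, such that each $\oH_2(X_w)\subset\oH_2(X)$ is an orthogonal sum of subgroups each of which comes from a single summand.}

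Let $V$ be the connected sum of the $E_8$-plumbing with $\mathbf{CP}^2$, and let $Q=V\cup_\Sigma(-\Delta)$. The simply connected manifolds $V$ and $\Delta\sharp Q$ have the same intersection form and the same Kirby--Siebenmann invariant, so they are homeomorphic relative to the homology sphere $\Sigma$ \cite{Boy}. Hence the smooth manifold $U(V)/\Gamma$ is homeomorphic to $M_\Gamma\sharp Q'$, where $Q'$ is a sum of equally many copies of $Q$ and $-Q$. The second homology of each chamber of $U(V)$ is carried by a single lift of the punctured $Q'$. The form of $Q'$ is odd and indefinite and $\ks(Q')=0$, so by Freedman's classification we may give $Q'$ a smooth structure.

Homotopy equivalent closed aspherical $4$-manifolds with hyperbolic fundamental group are topologically $s$-cobordant; this is the $s$-rigidity of \cite[Section 1]{Khan}, which rests on \cite{BL}. Summing such a cobordism with $Q'\times[0,1]$ along an arc gives an $s$-cobordism between the smooth manifolds $U(V)/\Gamma$ and $N\sharp Q'$. The only obstruction to smoothing it relative to its boundary \cite{KS} lies in
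\[\oH^3(U(V)/\Gamma;\bfZ/2)\cong\oH^3(\Gamma;\bfZ/2).\]
Coxeter groups, and hence their subgroups of finite index, are good in the sense of Serre \cite[Proposition 3.6]{HMV}. The obstruction is therefore pulled back from a finite quotient of $\Gamma$, so it vanishes on a finite cover. We pass to this cover.

By the stable $s$-cobordism theorem \cite[1.1]{Quinn}, the cobordism becomes a smooth product after summing it with copies of $S^2\times S^2\times[0,1]$ along an arc. We let the arc start in the interior of a chamber and end outside the copies of $Q'$. Let $X$ be the universal cover of the first end, and use the product structure to transport to $X$ the lifts of the punctured copies of $Q'$ and $S^2\times S^2$ in the second end. On the homology of universal covers, the product structure induces the identification given by the two inclusions into the cobordism. So these summands are as claimed.

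\item\label{b} \emph{Let $B\subset B_0$ be domains in a simply connected Riemannian $4$-manifold $B^+$ without boundary, and let $A$ be a connection over $B^+$ for which $f=\|F\|_{B^+}$ is sufficiently small. Then there is a bundle map $\Phi\colon B_0\times\bfR^3\to E$ of pointwise norm at most $1$, independent of $B$, such that the following hold. The constants depend only on the domains, the metric, and the forms.}
\begin{enumerate}[label=(b\arabic*),leftmargin=1.2cm]
\item\label{b1} \emph{The Neumann Laplacian $d_A^*d_A$ on $B$ has three eigenvalues of size $O(f^2)$, and the others are bounded away from zero. We write $K_B$ for the span of the first three eigensections and $\Pi_B$ for restriction to $B$ followed by orthogonal projection to $K_B$.}
\item\label{b2} \emph{Each $s\in K_B$ satisfies $\|s-\Phi v\|_B=O(f|v|)$ for some $v\in\bfR^3$ with $|v|$ comparable to $\|s\|$. For any $v$, this estimate holds for $s=\Pi_B\Phi v$.}
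\item\label{b3} \emph{If $s\in K_B$ and $\omega$ is a closed $2$-form supported in the interior of $B$, then $\int\langle F,s\rangle\wedge\omega=O(f^2\|s\|)$.}
\item\label{b4} \emph{For $2$-forms $\omega,\omega'$ supported in $B_0$,}
\[\textstyle\int\langle\Phi v,\Phi v'\rangle\,\omega\wedge\omega'=\langle v,v'\rangle\int\omega\wedge\omega'+O(f|v||v'|).\]
\end{enumerate}

Cover $B^+$ by small convex balls. The nerve is simply connected, so there is a finite subfamily covering $B_0$ whose nerve is connected and has all its loops contractible in the nerve of a larger finite subfamily. On the balls of the latter, Uhlenbeck's theorem \cite[Theorem 1.3]{Uhl} gives oriented orthonormal frames $u_\alpha$ with $\|d_Au_\alpha\|_{L^4}=O(f)$. By the Poincar\'e inequality, the transition functions are within $O(f)$ in $L^4$ of constants in $\SO(3)$, and these constants satisfy the cocycle condition up to $O(f)$. Rotate the frames so that the constants are trivial along a maximal tree of the smaller nerve. Then all constants of the smaller nerve are within $O(f)$ of $1$. For a partition of unity $(\chi_\alpha)$ on $B_0$, the map $\Phi=\sum\chi_\alpha u_\alpha$ therefore satisfies $\|d_A\Phi\|_{L^4}=O(f)$, and it is within $O(f)$ of $u_\alpha$ in $L^4$ where both are defined. This gives \ref{b4}.

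Let $s$ be a section over $B$ and let $v$ be the mean of $\Phi^*s$. The Kato and Sobolev inequalities give $\|s\|_{L^4}=O(\|s\|+\|d_As\|)$, so the Poincar\'e inequality for $\Phi^*s$ yields
\begin{equation}\label{eq:poincare}
\|s-\Phi v\|=O(\|d_As\|+f\|s\|).
\end{equation}
Thus the Rayleigh quotient is $O(f^2)$ on $\Phi(\bfR^3)$ and is bounded away from zero on its orthogonal complement, which proves \ref{b1}. The first part of \ref{b2} follows from \eqref{eq:poincare} and the second from the spectral gap. For \ref{b3}, let $\phi_1,\phi_2,\phi_3$ be the images under $\Phi$ of the standard basis. Wedging the identity
\[d\langle d_A\phi_1,\phi_2\rangle=\langle F,\phi_1\times\phi_2\rangle-\langle d_A\phi_1\wedge d_A\phi_2\rangle\]
with $\omega$ and using $\|\phi_1\times\phi_2-\phi_3\|=O(f)$, we find $\int\langle F,\phi_3\rangle\wedge\omega=O(f^2)$. Now permute the indices cyclically and apply \ref{b2}.

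\item\label{c} \emph{Let $E$ be trivial over a compact oriented $4$-orbifold $Y$ with boundary $S^3$. Then the distance from $q(Y)$ to $120\kappa\bfZ$ tends to zero with $\|F|_{\partial Y}\|_{L^2(\partial Y)}$, uniformly in $Y$ and over any compact family of metrics on $S^3$.}

Indeed, modulo $120\kappa$ the number $q(Y)$ is the Chern--Simons invariant of $A|_{\partial Y}$. Uhlenbeck compactness in dimension $3$ \cite[Theorem 1.5]{Uhl} shows that a connection on $S^3$ with $L^2$-small curvature is $L^4$-small in some gauge, so its Chern--Simons invariant is small.
\end{enumerate}

\medskip
\noindent The proof is built on a moduli problem that depends on positive numbers $\eta,\ell_0,\varepsilon$, a finite convex set $T\subset W$ containing $1$, and a further positive number $\ell$. They will be fixed in this order. The ingredients are as follows.

\begin{enumerate}[label=(\Roman*),wide,itemsep=6pt]
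\item \emph{The positive classes.} Let $G$ be the mapping cylinder of the Seifert fibration $\Sigma\to S^2$, oriented so as to be negative definite. It is an orbifold with three singular points, of orders $2$, $3$, and $5$. Let the \emph{core} $V_w\subset X_w$ be the complement of an open collar, and let $V_w^+$ be a slightly larger open copy. Orient $X$ so that $\partial V_1=-\partial G$.

By \ref{a} we can choose classes $h_i\in\oH^2_c(X;\bfR)$ with $h_i\cdot h_k=\delta_{ik}$, together with elements $w_i\in W$ and summands $C_i$ (not necessarily distinct), with two properties. Firstly, $h_i$ is represented both by a closed form $\omega_i$ supported in the interior of $C_i$ and by a closed form $\omega_i'$ supported in the interior of $V_{w_i}$. Secondly, the $h_i$ with $w_i=w$ span a maximal positive subspace for $V_w$.

Choose a domain $\Omega_i$ that contains $C_i$, $V_{w_i}$, and every core or summand meeting one of these two. Choose disjoint exterior collars $S^3\times[0,2]$ of the summands. For a summand $C$, write $C^+=C\cup S^3\times[0,1)$ and call the rest of the collar its \emph{neck}. All these choices are made $\Gamma$-equivariantly, so there is an integer $D$ such that $\Omega_i$ and the collar of $C_i$ lie in
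\[\Omega_i^+=\mathrm{int}\textstyle\bigcup_{d(w,w_i)\le D}X_w\]
for all $i$. The sets $C_i^+$, $V_w^+$, and $\Omega_i^+$ are simply connected. Fix invariant metrics on the $C^+$ that are round cylinders near their ends. Extend them to an invariant metric on $X$ in which each neck is a round cylinder of length $\ell_0$.

\item\label{II} \emph{The orbifold.} Let $\cH$ be the finite set of walls with chambers of $T$ on both sides. Let $P$ be the union of the chambers of $T$, with its corners rounded transversally to these walls. Form the double of $P$. In the second copy of $P$, replace the core of the chamber $1$ by $G$ and every other core by the cone $D^4/\pi_1(\Sigma)$. This gives a closed oriented orbifold $Z\supset P$ whose singular points outside $G$ have order $120$. Extend the metric of $P$ to a metric $g$ on $Z$.

The smooth part of $Z$ is simply connected, because $P$ is simply connected and $\pi_1(\partial P)$ surjects onto the fundamental group of the smooth part of the second copy. From now on we only consider indices $i$ with $w_i\in T$. Their number is $b^+=b^+(Z)$.

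The Seifert fibration defines an orbifold line bundle $L$ over $G$. Its isotropy representations are faithful, it is trivialised over $\partial G$, and $c_1(L)^2=-1/30$ \cite{FS}. Extend $L$ trivially over $Z$ and set $E=\underline{\bfR}\oplus L$. Every connection on $E$ has $q(Z)=\kappa$.

\item \emph{The parameters.} Each $H\in\cH$ doubles to a $3$-sphere in $Z$. Choose thin tubular neighbourhoods of these spheres, with normal coordinates $r_H\in(-1,1)$, that miss $G$ and the $V_w^+$ and are disjoint for disjoint walls. Let $\chi,\psi\colon\bfR\to[0,1]$ be smooth non-decreasing functions that pass from $0$ to $1$ on $[\frac14,\frac38]$ and on $[\frac12,\frac34]$ respectively. Let $\rho\ge0$ be a bump function on $(-1,1)$ that equals $1$ on $[-\frac12,\frac12]$. For $t\in\bfR^\cH$ put
\[g_t=g+\ell^2\sum_{H\in\cH}\psi(t_H)\rho(r_H)\,dr_H^2 .\]
Norms and self-dual parts on $Z$ refer to $g_t$. Call $i$ \emph{inner} if $d(w_i,W\setminus T)>D+1$, and set
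\[\theta_i(t)=1-\prod_{d(w_i,H)\le D}(1-\chi(t_H))\ \text{ for inner }i,\qquad\theta_i(t)=1\ \text{ otherwise.}\]
The form $\omega_i(t)=(1-\theta_i)\omega_i+\theta_i\omega_i'$ represents $h_i$. If $\theta_i<1$, then $\Omega_i^+\subset P$ and $g_t$ agrees there with the invariant metric.

\item \emph{The configurations.} We say that $w\in T$ is \emph{near} a wall or a subset of $W$ if it has distance at most $4D+1$ from it. We call $w$ \emph{exposed} if it is near $W\setminus T$ or near a wall with $t_H\ge\frac18$. Let $e_w(A,t)$ be the energy on $X_w\cap P$. Let $\cU$ be the open set of pairs $(A,t)$, with $A$ an $L^2_3$-connection on $E$, such that
\[e_w<\varepsilon\ \text{ for all exposed }w\qquad\text{and}\qquad\|F\|^2_{C_i^+}<\eta\ \text{ for all inner }i.\]
For small $\eta$ and $\varepsilon$, fact \ref{b} lets us define spaces of $E$-valued $2$-forms over $\cU$ by
\[\cB_i=\begin{cases}
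K_{C_i}\cdot\omega_i&\text{if }\theta_i=0,\\
\{(1-\theta_i)(\Pi_{C_i}s)\,\omega_i+\theta_i(\Pi_{V_{w_i}}s)\,\omega_i'\mid s\in K_{\Omega_i}\}&\text{if }0<\theta_i<1,\\
K_{V_{w_i}}\cdot\omega_i'&\text{if }\theta_i=1.
\end{cases}\]
They are $3$-dimensional by \eqref{eq:positive} below. The middle formula makes sense on a neighbourhood of the closure of $\{0<\theta_i<1\}$. There it agrees with the other two at $\theta_i=0,1$, since by \ref{b2} both projections are isomorphisms on $K_{\Omega_i}$. By the spectral gap and interior regularity, $\cB_i$ is thus a smooth gauge-equivariant vector bundle over $\cU$ consisting of $L^2_3$-forms.

\item \emph{The equations.} For $(A,t)\in\cU$ and $\beta_i\in\cB_i$, write $\beta=\sum_i\beta_i$ and consider
\begin{align}
(F+\beta)^+&=0,\label{eq:asd}\\
t&=\tau(e(A,t)),\label{eq:switch}
\end{align}
where $\tau\colon\bfR^T\to\bfR^\cH$ is constructed in \ref{e}. Let $u$ be the unit section of $\underline{\bfR}\subset E$. We also consider \emph{abelian solutions}, in which $A$ comes from a connection on $L$ and $\beta_i=\xi_i\,u\,\omega_i(t)$ with $\xi_i\in\bfR$. These are not required to lie over $\cU$.
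\end{enumerate}

\medskip
\noindent Given $t$, let $R_i$ be the union of $C_i^+$ (if $\theta_i<1$) and $V_{w_i}^+$ (if $\theta_i>0$). It contains the support of $\beta_i$. A measurable set $Y\subset Z$ is \emph{admissible} if each $R_i$ lies in $Y$ or in its complement. A summand is \emph{undisturbed} if it equals $C_i$ for some $i$ such that $\theta_k=0$ whenever $d(w_k,w_i)\le2D$. For an undisturbed summand $C$, every $R_k$ that meets $C$ or its collar equals $C^+$. We continue our list of facts.

\begin{enumerate}[resume*=facts]
\item\label{d} \emph{For small $\eta$ there is a $c_0>0$, and then for any $\ell_0$ and small $\varepsilon$ there is a $c>0$, such that the following holds for all $T$ and $\ell$. Every solution of \eqref{eq:asd} that is abelian or lies over $\cU$ satisfies}
\[q(Y)\ge\tfrac12\|F+\beta\|_Y^2,\qquad q(Y)\ge c\|F\|_Y^2,\qquad q(C^+)\ge c_0\|F\|_{C^+}^2\]
\emph{for all admissible $Y$ and all undisturbed summands $C$.}

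Since $F+\beta$ is anti-self-dual,
\[q(Y)=\|F+\beta\|_Y^2+2\int_Y\langle F\wedge\beta\rangle+\int_Y\langle\beta\wedge\beta\rangle .\]
Put $m^2=\sum_{R_i\subset Y}\|\beta_i\|^2$. Each $R_i$ meets boundedly many others, so $\|F\|_Y\le\|F+\beta\|_Y+O(m)$. It is therefore enough to show that
\begin{equation}\label{eq:two}
\int_Y\langle\beta\wedge\beta\rangle\ge c'm^2\quad\text{and}\quad\int_Y\langle F\wedge\beta\rangle=O(f\,m\,\|F\|_Y)
\end{equation}
for a constant $c'>0$ and a sufficiently small $f$. By additivity, we may assume that $Y$ either equals $C^+$ for an undisturbed summand or is disjoint from all such sets. Only finitely many configurations of domains and forms occur up to $\Gamma$, so the constants below are independent of $T$ and $\ell$.

For an abelian solution, the two integrals in \eqref{eq:two} are $\sum_{R_i\subset Y}\xi_i^2$ and $0$, because $c_1(L)\cdot h_i=0$. For a solution over $\cU$ and $Y=C^+$, we obtain \eqref{eq:two} with $f=\sqrt\eta$ from \ref{b2}--\ref{b4} for $C\subset C^+$. In both cases the constants for $Y=C^+$ do not involve $\ell_0$.

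In the remaining case, take $f=\sqrt\varepsilon$ and let $R_i\subset Y$. There is a $k$ with $d(w_k,w_i)\le2D$ and $\theta_k>0$, so all $w\in T$ within distance $D$ of $w_i$ are exposed. Hence we can apply \ref{b} to $\Omega_i\subset\Omega_i^+$ if $\theta_i<1$, and to $V_{w_i}\subset V_{w_i}^+$ if $\theta_i=1$. By \ref{b2}, there is a $v$ with $\|\beta_i-(\Phi v)\,\omega_i(t)\|=O(f|v|)$, where $|v|$ is comparable to the norm of the section defining $\beta_i$. Then \ref{b4} gives
\begin{equation}\label{eq:positive}
\int\langle\beta_i\wedge\beta_i\rangle=(1+O(f))\,|v|^2 ,
\end{equation}
and in particular $\|\beta_i\|$ is comparable to $|v|$.

Suppose next that $k\ne i$ and that the supports of $\beta_i$ and $\beta_k$ meet. After exchanging $i$ and $k$ if necessary, either $\theta_i<1$, or $\theta_i=\theta_k=1$ and $w_i=w_k$. In both cases, any of the two terms of $\beta_k$ whose support meets that of $\beta_i$ lives on a core or summand inside the domain of $\Phi$. As $h_i\cdot h_k=0$, applying \ref{b2} and \ref{b4} to each such term gives
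\[\int\langle\beta_i\wedge\beta_k\rangle=O(f\|\beta_i\|\|\beta_k\|).\]
Finally, applying \ref{b3} to those of $C_i\subset C_i^+$ and $V_{w_i}\subset V_{w_i}^+$ that make up $R_i$ gives $\int\langle F\wedge\beta_i\rangle=O(f\|F\|_{R_i}\|\beta_i\|)$. Summing these estimates proves \eqref{eq:two}.
\end{enumerate}

\medskip
\noindent We now fix $\eta$, $\ell_0$, and $\varepsilon$ as in \ref{d}, with three additional requirements. Firstly, a closed $2$-form with periods in $2\pi\bfZ$ is to be exact on $C$ if its energy on $C^+$ is less than $\eta$, and exact on $V_w$ if its energy on $V_w^+$ is less than $\varepsilon$. Secondly, $\ell_0$ is so large that on the round sphere, $\|F|_{\partial Y}\|^2\le2\kappa/\ell_0$ makes the distance in \ref{c} less than $\min(\kappa,c_0\eta/2)$. Thirdly, $\varepsilon$ times the cardinality of a $D$-ball in $W$ is at most $\eta/2$. We also fix an integer $n\ge4\kappa/(c\varepsilon)$. By \ref{d} for $Y=Z$, a solution of \eqref{eq:asd} has $e_w>\varepsilon/4$ for at most $n$ elements $w$.

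\begin{enumerate}[resume*=facts]
\item\label{e} \emph{If $T$ contains a sufficiently large ball around $1$, there is a continuous map $\tau^0\colon\bfR^T\to[0,1]^\cH$ such that for all $e\in\bfR^T$:}
\begin{enumerate}[label=(e\arabic*),leftmargin=1.2cm]
\item\label{e1} \emph{The walls with $\tau^0_H(e)>0$ are pairwise disjoint, and $e_w<\varepsilon/2$ for all $w$ near one of them.}
\item\label{e2} \emph{Suppose that at most $n$ coordinates of $e$ exceed $\varepsilon/4$, and that $e_w>\varepsilon/2$ for some $w$ near $W\setminus T$. Then there are a wall with $\tau_H^0(e)=1$ and an $x\in T$ with $e_x>\varepsilon/4$ such that $H$ separates $1$ from $x$ and neither is near $H$.}
\end{enumerate}

We first claim that for each $r$ there is an $r'>r$ with the following property. Suppose we are given $x$ with $d(1,x)\ge r'$, a set $S\subset W$ of at most $n$ elements, and at most $2^n$ walls at distance at least $r'$ from $1$. Then some wall separates $1$ from $x$, has distance at least $r$ from $1$ and more than $4D+1$ from $S$, and is disjoint from the given walls.

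Let geodesic triangles in the Cayley graph be $\delta$-slim for an integer $\delta$, and let $\nu(a)$ be the number of walls within distance $a$ of a vertex. Choose an integer
\[b>\nu(r)+n\,\nu(4D+1)+2^n\nu(2\delta)\]
larger than $r$, and put $r'=b+4\delta+2$. The initial segment $\gamma$ of length $b$ of a geodesic from $1$ to $x$ crosses $b$ distinct walls, all separating $1$ from $x$. It suffices to show that a given wall $H'$ meets at most $\nu(2\delta)$ of them. Take a geodesic from $1$ to a point $y'$ of the carrier of $H'$, and let $z$ be its vertex at distance $b+2\delta+1$ from $1$. Then $z$ has distance more than $2\delta$ from both $\gamma$ and the carrier of $H'$. If $H$ crosses $\gamma$ and meets $H'$, then its carrier contains a vertex $p$ of $\gamma$ and a point $y$ of the carrier of $H'$. In a geodesic quadrilateral with corners $1,p,y,y'$, the point $z$ is within $2\delta$ of one of the three other sides. As carriers are convex, this must be the side from $p$ to $y$, and so $d(z,H)\le2\delta$. This proves the claim.

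Put $r_n=4D+2$ and $r_{j-1}=r_j'$, and let $T$ contain the ball of radius $r_0+4D+1$. Let $\mathcal S$ be the set of subsets of $T$ that have at most $n$ elements and contain an element near $W\setminus T$. Such an element has distance at least $r_0$ from $1$. By the claim and induction on $|S|$, we find for each $S\in\mathcal S$ a wall $H(S)\in\cH$ that
\begin{itemize}
\item separates $1$ from an element of $S$,
\item has distance at least $r_{|S|}$ from $1$ and more than $4D+1$ from $S$, and
\item is disjoint from $H(S')$ for all $S'\in\mathcal S$ with $S'\subsetneq S$.
\end{itemize}
Let $\lambda_S(e)$ be the length of the interval of those $a\in(\varepsilon/4,\varepsilon/2)$ for which $S=\{w\mid e_w>a\}$. It is continuous in $e$. Define
\[\tau^0_H(e)=\min\Big(1,\ \frac{4n}{\varepsilon}\sum_{H(S)=H}\lambda_S(e)\Big).\]
The sets $S$ with $\lambda_S(e)>0$ form a chain, and $e_w<\varepsilon/2$ outside each of them. This gives \ref{e1}. Under the hypotheses of \ref{e2}, all the superlevel sets in question belong to $\mathcal S$ and there are at most $n$ of them. One of them therefore has $\lambda_S(e)\ge\varepsilon/(4n)$, which gives \ref{e2}.
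\end{enumerate}

\medskip
\noindent We fix such a $T$. For $\tau$ we allow any smooth map whose coordinates differ from those of $\tau^0$ by less than $\frac1{16}$.

\begin{enumerate}[resume*=facts]
\item\label{f} \emph{For large $\ell$, every solution of \eqref{eq:asd} and \eqref{eq:switch} that is abelian or lies over $\cU$ has $e_w\le\varepsilon/2$ whenever $w$ is near $W\setminus T$ or near a wall with $t_H>\frac1{16}$. It also has $\|F\|^2_{C_i^+}\le\eta/2$ for all inner $i$.}

Near such walls the bound follows from \ref{e1}. Suppose that it fails near $W\setminus T$, and let $H$ and $x$ be as in \ref{e2}. Then $t_H>\frac34$, and by \ref{e1} no other wall meeting $H$ is stretched. So $g_t=g+\ell^2dr_H^2$ for $|r_H|\le\frac12$. The total energy is at most $\kappa/c$, so on one of these level spheres of $r_H$ the restriction of $F$ has squared norm at most $\kappa/(c\ell)$. The metrics on these spheres range over a compact family that is independent of $\ell$.

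Both sides of this sphere are admissible, since $\theta_i=1$ whenever $d(w_i,H)\le D$. Let $Y$ be the side that contains $X_x\cap P$. It does not contain $G$, so $E$ is trivial over it. By \ref{d} for both sides we have $0\le q(Y)\le\kappa$, so for large $\ell$ fact \ref{c} forces $q(Y)<c\varepsilon/4$. By \ref{d} again $e_x<\varepsilon/4$, which is a contradiction.

Now let $i$ be inner. If $C_i$ is not undisturbed, then all chambers that make up $\Omega_i^+$ are exposed, and the last bound follows from the choice of $\varepsilon$. If $C_i$ is undisturbed, then $\beta$ vanishes on its neck. So $F$ is anti-self-dual there, of energy at most $2\kappa$ by \ref{d}. Both sides of each cross-section of the neck are admissible. By the choice of $\ell_0$, the argument above gives a cross-section whose side $Y\supset C_i^+$ has $q(Y)<c_0\eta/2$. Hence $c_0\|F\|^2_{C_i^+}\le q(C_i^+)\le q(Y)<c_0\eta/2$.

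\item\label{g} \emph{For such $\ell$, the space $\mathcal M$ of gauge equivalence classes of solutions of \eqref{eq:asd} and \eqref{eq:switch} over $\cU$ is compact.}

Along a sequence of solutions, $t$ is bounded, and so are the energy and the $\|\beta_i\|$ by \ref{d} and its proof. By Kato's inequality and the mean value inequality, eigensections with bounded eigenvalue and bounded $L^2$-norm are uniformly bounded on the supports of $\omega_i$ and $\omega_i'$. So $\beta$ and $F^+=-\beta^+$ are uniformly bounded. Uhlenbeck's compactness argument (\cite{Uhl}, \cite[Section 4.4]{DK}, and \cite{FS} for orbifolds) therefore applies: a subsequence converges up to gauge away from finitely many points, at each of which an instanton bubbles off. At a point whose local group has order $j$, the bubble has energy at least $120\kappa/j$, since it lifts to a nontrivial instanton on $\bfR^4$.

Suppose there is a bubble. As $\beta$ is bounded and $\|F+\beta\|^2\le2\kappa$, it sits at a singular point of order $120$ and has energy at least $\kappa$. Near this point $\beta$ vanishes, so the complement $Y$ of any small ball around it is admissible and has $q(Y)\to0$. By \ref{d} the limit is flat. But a flat orbifold connection on $E$ has nontrivial holonomy around the singular point of order $3$, whereas the smooth part of $Z$ is simply connected.

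So there is no bubble, and the connections converge up to gauge weakly in $L^p_1$ for some $p>4$. Applying elliptic regularity alternately to the eigensections and to \eqref{eq:asd} gives smooth convergence of a subsequence. The limit lies over $\cU$ by \ref{f}.

\item\label{h} \emph{For a suitable $\tau$, the points of $\mathcal M$ with nontrivial stabiliser are the abelian solutions of \eqref{eq:asd} and \eqref{eq:switch}. They are nondegenerate among abelian configurations, and their number is odd.}

Holonomy groups are connected by \ref{II}, and they are nontrivial since $\kappa\ne0$. So a connection with nontrivial stabiliser preserves a splitting $E=\underline{\bfR}\oplus L'$ and has stabiliser $\SO(2)$. Write
\[c_1(L')=a\,c_1(L)+\textstyle\sum_{w\in T}x_w,\]
with $a\in\bfR$ and $x_w$ an integral class supported in $V_w$. Over $\cU$, the class $c_1(L')$ vanishes on $C_i$ if $\theta_i<1$ and on $V_{w_i}$ if $\theta_i=1$, by the choice of $\eta$ and $\varepsilon$. So it is orthogonal to all $h_i$, and each nonzero $x_w$ has $x_w^2\le-1$. Since $c_1(L')^2=p_1(E)=-1/30$, all $x_w$ vanish and $a=\pm1$. As $Z$ has no nontrivial flat line bundles, $L'\cong L^{\pm1}$. The invariant part of each $K_B$ is spanned by the parallel section, because the scalar Neumann Laplacian has no other small eigenvalue. Hence the solution is abelian. Conversely, abelian solutions lie over $\cU$ by \ref{f}. As $c_1(L)\neq-c_1(L)$, two of them are gauge equivalent on $E$ only if they are so on $L$.

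For fixed $t$, the abelian version of \eqref{eq:asd} is an inhomogeneous linear equation. We have $b_1(Z)=0$, and the $h_i$ span a maximal positive subspace, so they project to a basis of the self-dual harmonic forms. Hence the equation has a unique solution $(A_t,\xi_t)$ up to gauge, which is nondegenerate and depends smoothly on $t$. The abelian solutions of both equations thus correspond to the zeros of
\[\bfR^\cH\to\bfR^\cH,\qquad t\mapsto t-\tau(e(A_t,t)).\]
Since $\tau$ is bounded, this map is proper and of degree one. Choose $\tau$ within $\frac1{32}$ of $\tau^0$ and add a small generic constant to it. Then $0$ is a regular value, and the claim follows.
\end{enumerate}

\medskip
\noindent We can now finish the proof. Modulo gauge, the equations \eqref{eq:asd} and \eqref{eq:switch} define a smooth Fredholm section. Up to compact terms, its linearisation is the usual anti-self-duality operator with $3b^++|\cH|$ additional variables and $|\cH|$ additional equations. By the orbifold index theorem \cite{Kaw}, the usual operator has index
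\[-2p_1(E)-3(1+b^+)+\textstyle\sum_z\iota_z .\]
Here $z$ runs over the singular points, and $\iota_z$ depends only on the isotropy representations at $z$ and vanishes if the one on $E$ is trivial. So only the three points of $G$ contribute. Without the term $-3b^+$, this expression is Fintushel and Stern's invariant $R(2,3,5)=1$ \cite[Sections 6 and 10]{FS}. Our section therefore has index $1$.

On a slice at an abelian solution, the linearisation has index $2$, because the stabiliser is $1$-dimensional. It splits into its $\SO(2)$-invariant part, which is invertible by \ref{h}, and a complex linear map between representations of weight one, which must then have complex index $1$. We make the latter surjective by a small equivariant perturbation of finite rank that is supported near this orbit and vanishes on the fixed set. Near this orbit, the quotient of the zero set is then $\mathbf C/\SO(2)$, a half-open interval.

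Away from the abelian solutions the gauge group acts freely, so a further small generic perturbation makes the section transverse to zero (compare \cite[Sections 4.2 and 4.3]{DK}). Fredholm maps are locally proper, so by \ref{g} the zero set stays compact if the perturbations are small and supported close to $\mathcal M$. The result is a compact $1$-manifold whose boundary points are the abelian solutions. By \ref{h} their number is odd, which is impossible. So $N$ does not exist.\qed

\begin{nrem}
The choice of $\Sigma$ matters: for a homology sphere that bounds a smooth contractible manifold, the same construction gives smooth manifolds. Hyperbolicity of $W$ is used in an essential way in \ref{e}. In particular, the proof does not cover the hyperbolised manifold considered in \cite[Remark (a)]{DFL}, and it does not decide whether every closed aspherical $5$-manifold can be triangulated.
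\end{nrem}

\subsection*{Proof of Theorem~\ref{thm:B}}
We first check that $\chi(M_\Gamma)\ne0$. Let $f_j$ be the number of $j$-simplices in the triangulation of $\Sigma$, so that $f_2=2f_3$ and $f_3=f_1-f_0$. Since the triangulation is flag and has no empty squares, each vertex link is a $2$-sphere whose vertices have degree at least $5$. It therefore has at least $12$ vertices, and so $f_1\ge6f_0$. Counting the cubes of the Davis complex gives
\[\frac{\chi(M_\Gamma)}{[W:\Gamma]}=1-\frac{f_0}2+\frac{f_1}4-\frac{f_2}8+\frac{f_3}{16}=\frac{16-5f_0+f_1}{16}>0 .\]

Now give $M_\Gamma\times S^1$ any smooth structure, and suppose that a finite cover fibres smoothly over $S^1$. After passing to a further cover and shrinking $\Gamma$, we may assume that its fundamental group is $\Gamma\times\bfZ$. A component of the fibre is a closed smooth aspherical $4$-manifold whose fundamental group is the kernel of a nontrivial homomorphism $\varphi\colon\Gamma\times\bfZ\to\bfZ$.

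If $\varphi$ is nontrivial on the factor $\bfZ$, then its kernel projects isomorphically onto a subgroup of finite index in $\Gamma$. This contradicts Theorem~\ref{thm:A}, which we proved for all such subgroups. Otherwise the kernel is $K\times\bfZ$ with $K=\ker(\varphi|_\Gamma)$. Then $K$ has finite-dimensional rational homology, so the Wang sequence of the corresponding infinite cyclic cover gives $\chi(M_\Gamma)=0$. This is again a contradiction.\qed

\begin{thebibliography}{DHHRS}

\bibitem[BL]{BL} A.~Bartels and W.~L\"uck, \emph{The Borel conjecture for hyperbolic and CAT(0)-groups}, Ann. of Math. \textbf{175} (2012), 631--689.

\bibitem[Boy]{Boy} S.~Boyer, \emph{Simply-connected $4$-manifolds with a given boundary}, Trans. Amer. Math. Soc. \textbf{298} (1986), 331--357.

\bibitem[Dav83]{Dav83} M.~W.~Davis, \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. \textbf{117} (1983), 293--324.

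\bibitem[Dav08]{Dav08} M.~W.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[DFL]{DFL} M.~W.~Davis, J.~Fowler, and J.-F.~Lafont, \emph{Aspherical manifolds that cannot be triangulated}, Algebr. Geom. Topol. \textbf{14} (2014), 795--803.

\bibitem[DH]{DH} M.~W.~Davis and J.-C.~Hausmann, \emph{Aspherical manifolds without smooth or PL structure}, Lecture Notes in Math. \textbf{1370}, Springer, 1989, 135--142.

\bibitem[DHHRS]{DHHRS} M.~W.~Davis, K.~Hayden, J.~Huang, D.~Ruberman, and N.~Sunukjian, \emph{Exotic aspherical $4$-manifolds}, arXiv:2411.19400.

\bibitem[DJ]{DJ} M.~W.~Davis and T.~Januszkiewicz, \emph{Hyperbolization of polyhedra}, J. Differential Geom. \textbf{34} (1991), 347--388.

\bibitem[Don83]{Don83} S.~K.~Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. \textbf{18} (1983), 279--315.

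\bibitem[Don86]{Don86} S.~K.~Donaldson, \emph{Connections, cohomology and the intersection forms of $4$-manifolds}, J. Differential Geom. \textbf{24} (1986), 275--341.

\bibitem[DK]{DK} S.~K.~Donaldson and P.~B.~Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem[FS]{FS} R.~Fintushel and R.~J.~Stern, \emph{Pseudofree orbifolds}, Ann. of Math. \textbf{122} (1985), 335--364.

\bibitem[FQ]{FQ} M.~H.~Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem[Fur]{Fur} M.~Furuta, \emph{Monopole equation and the $\frac{11}{8}$-conjecture}, Math. Res. Lett. \textbf{8} (2001), 279--291.

\bibitem[HMV]{HMV} S.~Hughes, P.~M\"oller, and O.~Varghese, \emph{Profinite properties of Coxeter groups}, arXiv:2505.08701.

\bibitem[Kaw]{Kaw} T.~Kawasaki, \emph{The index of elliptic operators over $V$-manifolds}, Nagoya Math. J. \textbf{84} (1981), 135--157.

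\bibitem[Kha]{Khan} Q.~Khan, \emph{Homotopy invariance of $4$-manifold decompositions: connected sums}, Topology Appl. \textbf{159} (2012), 3432--3444.

\bibitem[KS]{KS} R.~C.~Kirby and L.~C.~Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Princeton University Press, 1977.

\bibitem[Ope]{OAI} OpenAI, \emph{A PD4 group without an aspherical manifold model}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem[PS]{PS} P.~Przytycki and J.~\'Swi\c{a}tkowski, \emph{Flag-no-square triangulations and Gromov boundaries in dimension $3$}, Groups Geom. Dyn. \textbf{3} (2009), 453--468.

\bibitem[Qui]{Quinn} F.~Quinn, \emph{The stable topology of $4$-manifolds}, Topology Appl. \textbf{15} (1983), 71--77.

\bibitem[Tau84]{Tau84} C.~H.~Taubes, \emph{Self-dual connections on $4$-manifolds with indefinite intersection matrix}, J. Differential Geom. \textbf{19} (1984), 517--560.

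\bibitem[Tau87]{Tau87} C.~H.~Taubes, \emph{Gauge theory on asymptotically periodic $4$-manifolds}, J. Differential Geom. \textbf{25} (1987), 363--430.

\bibitem[Uhl]{Uhl} K.~K.~Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.

\bibitem[Zen]{Zen} R.~Zentner, \emph{A vanishing result for a Casson-type instanton invariant}, arXiv:0911.2772.

\end{thebibliography}

\end{document}
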